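\documentclass[reqno,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title[Large eigenvalues and scalar curvature]{Large eigenvalues under volume and scalar curvature constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the normalized $k$-th Steklov and Laplace eigenvalues of a compact three-manifold are at most $C((k+\gamma)^{2/3}+Y_-)$, where $C$ is universal, $\gamma\le b_1$ is a three-dimensional analogue of the genus and $Y_-$ is the negative part of the Yamabe constant. Thus Korevaar's bound for surfaces extends to three-manifolds of non-negative scalar curvature, and large eigenvalues at fixed volume and boundary area force the Yamabe constant to $-\infty$. Each term has the optimal order, and the inequality fails on the ball in every dimension at least four. When the boundary metric is prescribed, we bound the Steklov eigenvalues of spin manifolds of any dimension using only lower bounds for the scalar and mean curvatures.
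\end{abstract}

\maketitle

\section{\bf Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $m\ge2$ with smooth boundary $\Sigma$. A number $\sigma$ is a \emph{Steklov eigenvalue} if there is a non-zero harmonic function $u$ whose outward normal derivative along $\Sigma$ equals $\sigma u$. We list these eigenvalues with multiplicity as $0=\sigma_0<\sigma_1\le\cdots$, and refer to \cite{CGGS} for background. The eigenvalues of the Laplacian with Neumann condition are denoted by $0=\lambda_0<\lambda_1\le\cdots$. When only these are considered, $\Sigma$ may be empty. Writing $|\cdot|$ for volumes, we form the scale-invariant quantities
\[
\bar\sigma_k(M,g)=\sigma_k\,|\Sigma|\,|M|^{\frac{2-m}{m}},\qquad
\bar\lambda_k(M,g)=\lambda_k\,|M|^{\frac2m}.
\]
This paper is about the following question: what must happen to a metric for these quantities to be large?

On a surface, only the topology can make them large. After the work of Hersch \cite{He} and Yang--Yau \cite{YY} on $\lambda_1$, Korevaar \cite{Kor} bounded every $\bar\lambda_k$ in terms of $k$ and the genus $\gamma$. Hassannezhad \cite{Ha} obtained the additive form
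\begin{equation}\label{eq:surfaces}
\bar\lambda_k\le C(k+\gamma),\qquad \bar\sigma_k\le C(k+\gamma).
\end{equation}

No topological bound exists for $m\ge3$. Colbois and Dodziuk \cite{CD} showed that $\bar\lambda_1$ is unbounded on every closed manifold. Colbois, El Soufi and Girouard \cite{CEG19} showed that $\sigma_1$ is unbounded among metrics with prescribed restriction to $\Sigma$. Examples in which the volume is fixed as well were found by Cianci and Girouard \cite{CG} for $m\ge4$. Girouard and Polymerakis \cite{GP}, whose paper is our starting point, reached dimension three by means of warped products.

Upper bounds in these dimensions have required strong geometric information: a lower bound for the Ricci curvature of a conformal metric \cite{Bu,Kor,GNY,CEG11,Ha}, or a bound for the conformal volume \cite{LY,FS,CPV}. Lower bounds for the \emph{scalar} curvature are known to control the bottom of the spectrum of certain open manifolds \cite{Da,MW,WZ}. However, they give no control on the doubling of balls, on which Korevaar's method relies. To our knowledge, it was not known whether $\bar\lambda_1$ is bounded among metrics of positive scalar curvature on $S^3$.

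We show that in dimension three the scalar curvature suffices. Let $R$ be the scalar curvature and let $H$ be the sum of the principal curvatures of $\Sigma$, positive for a Euclidean ball. For $m=3$, the \emph{Yamabe constant} is the conformal invariant
\[
Y(M,[g])=\inf_{\phi>0}\frac{\int_M(8|\nabla\phi|^2+R\phi^2)+2\int_\Sigma H\phi^2}{(\int_M\phi^6)^{1/3}}.
\]
We write $x_\pm=\max\{\pm x,0\}$. If $H\ge0$ or $\Sigma=\emptyset$, then $Y_-\le\|R_-\|_{L^{3/2}}$ by H\"older's inequality.

In analogy with Riemann's definition of the genus, let $\gamma(M)$ be the largest number of disjoint, properly embedded, two-sided spheres, projective planes and discs whose union does not disconnect $M$. Such surfaces define independent classes in $H^1(M;\R)$, so $\gamma(M)\le b_1(M)$. This invariant vanishes for the ball, for the sphere, and for all orientable irreducible manifolds with empty or incompressible boundary.

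\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that every compact connected Riemannian three-manifold satisfies, for all $k\ge1$,
\[
\bar\lambda_k(M,g)\le C\big((k+\gamma(M))^{2/3}+Y(M,[g])_-\big)
\]
and, if its boundary is non-empty,
\begin{equation}\label{eq:main}
\bar\sigma_k(M,g)\le C\big((k+\gamma(M))^{2/3}+Y(M,[g])_-\big).
\end{equation}
The right-hand side also bounds $\bar\sigma_k(\Omega,g)$ for every smooth compact domain $\Omega\subset M$.
\end{theorem}

Two consequences follow at once. The first is Buser's inequality \cite{Bu} with scalar curvature in place of Ricci curvature. The second applies to the three-dimensional examples of \cite{GP}, and to any others with the same properties.

\begin{cor}
Let $M$ be a compact connected three-manifold.
\begin{enumerate}
\item If $R\ge-\kappa^2$, and $\Sigma$ is empty or satisfies $H\ge0$, then
\[
\lambda_k(M,g)\le C\kappa^2+C\Big(\frac{k+\gamma(M)}{|M|}\Big)^{2/3}.
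\]
\item If metrics $g_\eps$ have fixed volume and boundary area, and $\sigma_1(M,g_\eps)\to\infty$ as $\eps\to0$, then $Y(M,[g_\eps])\le-c\,\bar\sigma_1(M,g_\eps)$ for small $\eps$, with $c>0$ universal. In particular, $Y(M,[g_\eps])\to-\infty$.
\end{enumerate}
\end{cor}

None of the exponents of $k$, $\gamma$ and $Y_-$ in \eqref{eq:main} can be lowered; see Proposition~\ref{prop:sharp}. Moreover, three is the last dimension in which an inequality of this kind holds.

\begin{theorem}\label{thm:four}
For every $m\ge4$, the ball $B^m$ carries metrics with arbitrarily large $\bar\sigma_1$, each of which is conformal to a flat metric with $H>0$.
\end{theorem}

The boundary metric varies in Theorem~\ref{thm:four}. If it is prescribed, as in \cite{CEG19,CG,GP}, then scalar curvature controls the Steklov spectrum of a spin manifold in every dimension, even without a volume constraint. Let $0<a_1\le a_2\le\cdots$ be the positive eigenvalues of the Dirac operator $D_\Sigma$ if $m$ is odd, and of $D_\Sigma\oplus(-D_\Sigma)$ if $m$ is even. They depend only on the metric and the spin structure induced on $\Sigma$.

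\begin{theorem}\label{thm:spin}
Let $(M,g)$ be a compact connected spin manifold of dimension $m\ge2$ with non-empty boundary, and put $r=2^{\lfloor m/2\rfloor}$. If $R\ge-\kappa^2$ and $H\ge-h$, where $\kappa,h\ge0$, then
\[
\sigma_k(M,g)\le4a_{2rk}+2(\kappa+h)\qquad\text{for all }k\ge1.
\]
\end{theorem}

This bound has the Weyl order $k^{1/(m-1)}$. Comparisons with the Laplace spectrum of $\Sigma$, such as \cite{CGH}, use bounds on sectional and principal curvatures instead. The proof of Theorem~\ref{thm:spin} is short. It combines the spinorial method of Hijazi--Montiel--Rold\'an \cite{HMR} and B\"ar \cite{Ba} with a spectral comparison in the spirit of Gallot--Meyer \cite{GM} and Bordoni \cite{Bo}.

\subsection{Test functions on three-manifolds}
Let $\nu$ be a probability measure on a three-manifold $M$. An \emph{$(n,C)$-family} for $\nu$ consists of Lipschitz functions $\vf_1,\dots,\vf_n\colon M\to[0,1]$ such that
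\begin{equation}\label{eq:family}
\vf_i\vf_j=0\quad(i\ne j),\qquad \int_M|\nabla\vf_i|^3\le C,\qquad\int_M\vf_i^2\,d\nu\ge\frac1{Cn}.
\end{equation}
This notion is conformally invariant. Theorem~\ref{thm:main} will be deduced from the following result.

\begin{theorem}\label{thm:test}
There is a universal constant $C$ with the following property. If $(M,g)$ is a compact connected three-manifold and $n\ge1+\gamma(M)+Y(M,[g])_-^{3/2}$ is an integer, then every probability measure with smooth positive density admits an $(n,C)$-family.
\end{theorem}

The proof does not use metric balls of any definite size. We first show, by potential theory alone, that if there is no such family, then $M$ resembles an electrical network in which many independent branches meet at almost perfectly conducting junctions. We then divide the branches at random into three classes, and compare the potential $u$ driving a current from the first class to the second with the potential $v$ driving a current from the first class to the third. Along the flow of $u$, the function $|\nabla v|$ must drop abruptly at the junctions. On the other hand, Stern's level set method \cite{St} bounds the Hessians of $u$ and $v$ in terms of scalar curvature and topology, and this excludes the drop.

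\subsection{Plan}
Section~\ref{sec:prelim} collects facts about surfaces, collars and capacities. Theorems~\ref{thm:test} and~\ref{thm:main} are proved in Section~\ref{sec:test}, and Theorem~\ref{thm:spin} in Section~\ref{sec:spin}. Section~\ref{sec:large} contains the examples.

\section{\bf Preliminary material}\label{sec:prelim}

In this section and the next, $M$ is a compact connected three-manifold with possibly empty boundary $\Sigma$. Integrals with no indicated measure, and the norms $\|\cdot\|_p$, refer to the Riemannian volume.

\subsection{Separating surfaces and collars}

\begin{lemma}\label{lem:euler}
Let $S\subset M$ be a compact, properly embedded, two-sided surface. If $M\smallsetminus S$ has at most $N$ components, then $\chi(S)\le2(N+\gamma(M))$.
\end{lemma}

\begin{proof}
Let $S'$ be the union of the components of $S$ with positive Euler characteristic. Consider the connected graph whose vertices are the components of $M\smallsetminus S'$ and whose edges are the components of $S'$. It has at most $N$ vertices. The edges outside a spanning tree form a family which does not disconnect $M$, so there are at most $\gamma(M)$ of them. Hence $S'$ has at most $N+\gamma(M)$ components, each with $\chi\le2$.
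\end{proof}

The next reduction is a simple instance of the smoothing of corners in \cite{Mi}.

\begin{lemma}\label{lem:collar}
There are a metric $g_1\in[g]$ and a metric $g_2$, which is a product near $\Sigma$, such that $\frac12g_1\le g_2\le2g_1$ and
\[
\int_M(R_{g_2})_-^{3/2}\,dV_{g_2}\le Y(M,[g])_-^{3/2}+1.
\]
\end{lemma}

\begin{proof}
If $Y\ge0$, let $\phi>0$ be a first eigenfunction, relative to $L^2(M)$, of the quadratic form in the definition of $Y$. Then $g_1=\phi^4g$ has $R\ge0$ and $H=0$. If $Y<0$, the infimum defining $Y$ is attained \cite{Tr,Es}, which gives $g_1\in[g]$ of unit volume with $R=Y$ and $H=0$. In both cases $\int R_-^{3/2}=Y_-^{3/2}$ for $g_1$. If $\Sigma=\emptyset$ we are done.

Otherwise write $g_1=dt^2+b_t$ near $\Sigma$. Fix a smooth function $\rho$ with $0\le\rho(t)\le t$, vanishing near $0$ and equal to $t$ for $t\ge1$. Let $g_2=dt^2+e_t$ with $e_t=b_{\delta\rho(t/\delta)}$. This changes the metric only for $t\le\delta$, and $g_2\to g_1$ uniformly as $\delta\to0$. We have
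\[
R_{g_2}=R_{e_t}-\tr_{e_t}e_t''+\tfrac34|e_t'|^2-\tfrac14(\tr_{e_t}e_t')^2 .
\]
The only term involving a negative power of $\delta$ is $\delta^{-1}\rho''(t/\delta)\tr_{b_s}b_s'$, where $s=\delta\rho(t/\delta)$. Since $H=0$, we have $\tr_{b_s}b_s'=O(s)$. Thus $R_{g_2}$ is bounded independently of $\delta$, and any small $\delta$ will do.
\end{proof}

\subsection{Capacities and potentials}
Assume that $g$ is a product near $\Sigma$, so that the double $\widehat M$ is a smooth closed Riemannian manifold. We set $\widehat M=M$ if $\Sigma=\emptyset$. A compact set $A\subset M$ is \emph{regular} if its double is a smooth three-dimensional submanifold with boundary of $\widehat M$, possibly empty or disconnected. By Sard's theorem applied to even functions on $\widehat M$, every compact set has arbitrarily small regular neighborhoods. These can be chosen connected if the set is connected.

Given a measure $\mu$ with smooth positive density, define
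\[
\|f\|=\Big(\int_M|\nabla f|^3+\int_M|f|^3\,d\mu\Big)^{1/3}.
\]
The \emph{capacity} $c(A)$ of a compact set $A$ is the infimum of $\|f\|^3$ over Lipschitz functions with $f\ge1$ on $A$. It is monotone and subadditive, and $c(A)\ge\mu(A)$. Multiplying competitors by constants slightly larger than $1$ shows that $c(A)$ is the infimum of the capacities of the regular neighborhoods of $A$. The following facts are standard in nonlinear potential theory (compare \cite{HKM}).

\begin{lemma}\label{lem:pot}
For a regular set $A$, the capacity is attained by a unique Lipschitz function $f_A\colon M\to[0,1]$, called its potential. Moreover:
\begin{enumerate}
\item[(a)] If $A\subset B$ are regular, then $f_A\le f_B$.
\item[(b)] If $\psi$ is Lipschitz and equal to a constant $a$ on $A$, then
\[
\int_M|\nabla f_A|\langle\nabla f_A,\nabla\psi\rangle+\int_Mf_A^2\psi\,d\mu=a\,c(A).
\]
\item[(c)] If $\psi\ge0$ is Lipschitz, then $\|\psi\,\nabla f_A/f_A\|_3\le2\|\psi\|$, the integrand being zero where $f_A=0$.
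\item[(d)] If $O\subset M$ is open and connected, $\mu(O)>1$ and $\eps>0$, then $O\smallsetminus\Sigma$ contains a connected regular set $A$ with $1\le c(A)\le1+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By strict convexity there is a unique minimizer $f$ in $W^{1,3}(M)$, and truncation gives $0\le f\le1$. Off the double of $A$, its even extension solves $\dv(|\nabla f|\nabla f)=\varrho f^2$ with $\varrho$ bounded, and it has constant boundary values. Bounded solutions of such equations on smooth domains are $C^{1,\alpha}$ up to the boundary \cite{Li}. Hence $f$ is Lipschitz.

Part (a) follows from uniqueness and the identity
\[
\|\min\{f_A,f_B\}\|^3+\|\max\{f_A,f_B\}\|^3=\|f_A\|^3+\|f_B\|^3.
\]
By minimality, the left-hand side in (b) is non-negative whenever $\psi\ge0$ on $A$. Applying this to $\pm(\psi-af)$ gives (b). For (c), apply it to $\psi^3(f+t)^{-2}$ with $t>0$. By H\"older's inequality, $X=\|\psi\nabla f/(f+t)\|_3$ satisfies $2X^3\le3X^2\|\psi\|+\|\psi\|^3$. Hence $X\le2\|\psi\|$, and we let $t\to0$.

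For (d), logarithmic cut-off functions show that points have zero capacity. The connected open set $O\smallsetminus\Sigma$ therefore contains finitely many closed balls, each of capacity less than $\eps/2$, whose union is connected and has measure greater than $1$. Order them so that all partial unions are connected. The first partial union with capacity at least $1$ has capacity less than $1+\eps/2$. Take a small connected regular neighborhood of it.
\end{proof}

We shall also use Clarkson's inequality, valid in any Euclidean space:
\begin{equation}\label{eq:clarkson}
\Big|\frac{x+y}2\Big|^3+\Big|\frac{x-y}2\Big|^3\le\frac{|x|^3+|y|^3}2 .
\end{equation}

\section{\bf Test functions on three-manifolds}\label{sec:test}

Until Subsection~\ref{sub:end}, the metric is assumed to be a product near $\Sigma$.

\subsection{An alternative}
We begin by making precise the network described in the introduction.

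\begin{defi}
Let $0<\eps<1/2$ and $N\ge1$. An \emph{$\eps$-star with $N$ branches} consists of a measure $\mu$ with smooth positive density, disjoint connected regular sets $A_1,\dots,A_N\subset M\smallsetminus\Sigma$ with potentials $f_j$, and Lipschitz functions $h_j\colon M\to[0,1]$ with $h_j=1$ on $A_j$, such that:
\begin{enumerate}
\item[(S1)] $1\le c(A_j)\le1+\eps$ and $\|h_j\|\le(1+6\eps)\|f_j\|$;
\item[(S2)] the sets $O_j=\{h_j>0\}$ are pairwise disjoint, and $\mu(O_j)\le\eps$;
\item[(S3)] $\int_M\big(\sum_jf_j^4\big)^{1/2}d\mu\le16\eps N$.
\end{enumerate}
\end{defi}

By Lemma~\ref{lem:pot}(b), the current leaving $A_j$ is absorbed by the measure $f_j^2\mu$, whose mass is about $1$. Condition (S3) says that these measures overlap heavily, although the branches $O_j$ are disjoint.

\begin{prop}\label{prop:alt}
For each $0<\eps<1/2$ there is $C_\eps$, depending only on $\eps$, with the following property. For any $n\ge1$ and any probability measure $\nu$ with smooth positive density, either $\nu$ admits an $(n,C_\eps)$-family, or $M$ contains an $\eps$-star with $N\ge n$ branches.
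\end{prop}

\begin{proof}
Set
\[
\beta=\eps e^{-1/\eps},\quad\theta=\eps^2\beta^3,\quad L=\frac{10}\theta,\quad N=\Big\lceil\frac{9L^3n}{\eps^2}\Big\rceil,\quad Q=\frac{48N}{\beta^3},
\]
and let $\mu=Q\nu$. The ratio $Q/n$ is bounded in terms of $\eps$, so we may choose $C_\eps\ge\max\{8L^3,Q/(\theta n)\}$ depending only on $\eps$. Suppose that there is no $(n,C_\eps)$-family.

\emph{Step 1: removing the bumps.} Call a Lipschitz function $\vf\colon M\to[0,1]$ a \emph{bump} if $\|\vf\|\le L$ and $\mu\{\vf=1\}\ge\theta$. Choose a maximal, possibly empty, family of bumps $\vf_1,\dots,\vf_q$ for which the sets $\{\vf_i\ge1/2\}$ are disjoint. Then $q<n$, since otherwise the functions $(2\vf_i-1)_+$ would provide an $(n,C_\eps)$-family. Each set $\{\vf_i\ge1/2\}$ has capacity at most $8L^3$. Their union is thus contained in a regular set $A_0$ with
\[
c(A_0)\le9L^3n\le\eps^2N.
\]
By maximality, no bump vanishes identically on $A_0$.

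\emph{Step 2: the sets $A_j$.} Let $1\le j\le N$, and suppose that disjoint regular sets $A_0,\dots,A_{j-1}$ have been chosen, with $c(A_i)\le1+\eps$ for $i\ge1$. Let $F_{j-1}$ be the potential of their union. Then $\|F_{j-1}\|^3\le3N$. We claim that some component of $\{F_{j-1}<\beta\}$ has $\mu$-measure greater than $1$.

Suppose not. The function $\vf=\min\{1,(2-2F_{j-1}/\beta)_+\}$ vanishes outside this open set and satisfies
\[
\int_M|\nabla\vf|^3\le\frac{24N}{\beta^3}=\frac Q2,\qquad\mu\{\vf=1\}\ge Q-\frac{24N}{\beta^3}=\frac Q2 .
\]
Each component contributes at most $1$ to $\int\vf^2d\mu$. We can therefore form at least $Q/8$ disjoint groups of components, each contributing between $1$ and $2$. The restriction of $\vf$ to a group, extended by zero, is Lipschitz. At most $Q/16$ of these functions have $\int|\nabla\vf|^3>8$. This leaves at least $Q/16\ge n$ functions, and hence an $(n,C_\eps)$-family. The claim follows.

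By Lemma~\ref{lem:pot}(d), there is a connected regular set $A_j\subset\{F_{j-1}<\beta\}\smallsetminus\Sigma$ with $1\le c(A_j)\le1+\eps$. It is disjoint from the previous sets, on which $F_{j-1}=1$. Let $f_j$ be its potential.

\emph{Step 3: the functions $h_j$.} Let $\Theta=1$ on $[0,\beta]$, $\Theta(t)=\eps\log(\eps/t)$ on $[\beta,\eps]$, and $\Theta=0$ on $[\eps,1]$. Put
\[
h_j=\frac{(f_j-\eps)_+}{1-\eps}\,\Theta(F_{j-1}).
\]
Then $h_j=1$ on $A_j$. Since $|\Theta'(t)|\le\eps/t$, Lemma~\ref{lem:pot}(c) gives
\[
\|h_j\|\le\frac{1+2\eps}{1-\eps}\|f_j\|\le(1+6\eps)\|f_j\|,
\]
which proves (S1). Moreover,
\begin{equation}\label{eq:Oj}
O_j\subset\{f_j>\eps\}\cap\{F_{j-1}<\eps\}.
\end{equation}
For $i<j$ we have $f_i\le F_{j-1}$ by Lemma~\ref{lem:pot}(a). Hence $O_i\cap O_j=\emptyset$.

\emph{Step 4: the measure estimates.} Let $G=\{F_0<1/2\}$ and $\psi=\min\{1,f_j/\theta\}$, so that $\|\psi\|\le2/\theta$. The function $\vf=\psi\min\{1,2-2F_0\}$ vanishes on $A_0$. By Lemma~\ref{lem:pot}(c) and $F_0\le1$,
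\[
\|\vf\|\le\|\psi\|+2\|\psi\nabla F_0\|_3\le5\|\psi\|\le L.
\]
As $\vf$ is not a bump, we obtain
\begin{equation}\label{eq:small}
\mu\big(G\cap\{f_j>\theta\}\big)<\theta .
\end{equation}
By \eqref{eq:Oj} and $F_0\le F_{j-1}$, the set in \eqref{eq:small} contains $O_j$. This proves (S2).

Finally, $\int_Mf_j^4d\mu\le\int_Mf_j^3d\mu\le2$, and \eqref{eq:small} gives $\int_Gf_j^4d\mu\le3\theta$. Also $\mu(M\smallsetminus G)\le8\|F_0\|^3\le8\eps^2N$. The Cauchy--Schwarz inequality on $G$ and on its complement yields
\[
\int_M\Big(\sum_jf_j^4\Big)^{1/2}d\mu\le(Q\cdot3\theta N)^{1/2}+(8\eps^2N\cdot2N)^{1/2}=16\eps N.\qedhere
\]
\end{proof}

\subsection{A Hessian estimate}
Curvature enters only through the next lemma. Its proof is Stern's combination of the Bochner, Gauss and Gauss--Bonnet formulas \cite{St}. This method was adapted to $p$-harmonic functions with $p<3$ in \cite{AMMO,CCLT}; we need it at the conformally invariant exponent $p=3$.

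\begin{lemma}\label{lem:hess}
Let $A^+,A^-\subset M\smallsetminus\Sigma$ be disjoint regular sets with at most $N$ components in total. Let $u_0$ be a Lipschitz function equal to $\pm1$ on $A^\pm$, and let $\eps>0$. Then there is a Lipschitz function $u\colon M\to[-1,1]$, equal to $\pm1$ on $A^\pm$, whose even extension is smooth on $\{|u|<1\}$, such that $\int|\nabla u|^3\le\int|\nabla u_0|^3+\eps$ and
\[
\int_{\{|u|\le1/2,\ \nabla u\ne0\}}\frac{|\nabla^2u|^2}{|\nabla u|}\le C\Big(N+\gamma(M)+\int_MR_-^{3/2}+\int_M|\nabla u|^3\Big).
\]
The constant $C$ is universal.
\end{lemma}

\begin{proof}
If $A^+$ or $A^-$ is empty, take $u$ constant. Otherwise, let $u$ minimize $\int(|\nabla u|^2+a^2)^{3/2}$ subject to $u=\pm1$ on $A^\pm$. Then $|u|\le1$, and the energy bound holds for small $a>0$. By reflection, \cite{Li} and Schauder theory, $u$ is Lipschitz and its even extension is smooth off the doubles of $A^\pm$. There it satisfies
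\begin{equation}\label{eq:EL}
T:=\tr\nabla^2u=-\frac{\nabla^2u(\nabla u,\nabla u)}{|\nabla u|^2+a^2}.
\end{equation}

Let $t\in(-1,1)$ be a regular value and $S_t=\{u=t\}$. Every component of $M\smallsetminus S_t$ contains a component of $A^+\cup A^-$, since otherwise replacing $u$ by $t$ on it would lower the energy. By symmetry, $S_t$ meets $\Sigma$ orthogonally and has geodesic boundary. Lemma~\ref{lem:euler} shows that its Gaussian curvature $K$ satisfies
\begin{equation}\label{eq:GB}
\int_{S_t}K=2\pi\chi(S_t)\le4\pi(N+\gamma(M)).
\end{equation}

Where $\nabla u\ne0$, put $e=\nabla u/|\nabla u|$. Decompose $\nabla^2u$ into its normal part $p=\nabla^2u(e,e)$, its mixed part $q\in e^\perp$ and its restriction $B$ to $e^\perp$. By \eqref{eq:EL}, $T=-\vartheta p$ with $0\le\vartheta\le1$. Hence
\[
\tr B=-(1+\vartheta)p,\qquad|B|^2\ge\tfrac12(1+\vartheta)^2p^2,\qquad|\nabla^2u|^2=p^2+2|q|^2+|B|^2\ge3T^2.
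\]
It follows that
\[
W:=|q|^2+|B|^2-\vartheta(1+\vartheta)p^2\ge0 .
\]
The level set has second fundamental form $B/|\nabla u|$. The Gauss equation thus reads $2\Ric(\nabla u,\nabla u)=(R-2K)|\nabla u|^2+(\tr B)^2-|B|^2$, and it gives
\begin{equation}\label{eq:gauss}
\begin{split}
W+\Ric(\nabla u,\nabla u)&=\tfrac12\big(|\nabla^2u|^2-T^2\big)+\big(\tfrac R2-K\big)|\nabla u|^2\\
&\ge\tfrac13|\nabla^2u|^2+\big(\tfrac R2-K\big)|\nabla u|^2.
\end{split}
\end{equation}

For $b>0$, let $\phi=(|\nabla u|^2+b^2)^{1/2}$ and $Z=\phi^{-1}(\nabla_{\nabla u}\nabla u-T\nabla u)$. Where $\nabla u\ne0$, Bochner's formula gives
\begin{align*}
\phi\dv Z&=|\nabla^2u|^2-T^2+\Ric(\nabla u,\nabla u)-\frac{|\nabla u|^2}{\phi^2}\big((1+\vartheta)p^2+|q|^2\big)\\
&\ge W+\Ric(\nabla u,\nabla u).
\end{align*}
At critical points $T=0$, so $\phi\dv Z=|\nabla^2u|^2\ge0$. In particular, $\dv Z$ is bounded below independently of $b$. By symmetry, $Z$ is tangent to $\Sigma$.

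Fix a smooth function $\eta\colon\R\to[0,1]$, compactly supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. Integrate $\eta(u)^2\dv Z$ by parts, use $|\langle Z,\nabla u\rangle|\le2|\nabla^2u||\nabla u|$, and let $b\to0$. By Fatou's lemma,
\[
\int_{\{\nabla u\ne0\}}\eta(u)^2\,\frac{W+\Ric(\nabla u,\nabla u)}{|\nabla u|}\le4\int_M\eta(u)|\eta'(u)||\nabla^2u||\nabla u|<\infty .
\]
The integrand on the left is bounded below, so the coarea formula applies to it. Set $X=\int_{\{\nabla u\ne0\}}\eta(u)^2|\nabla^2u|^2/|\nabla u|$. Using Sard's theorem, \eqref{eq:gauss} and \eqref{eq:GB}, we find first that $X<\infty$, and then that
\[
\tfrac13X\le\tfrac12\int_MR_-|\nabla u|+8\pi(N+\gamma(M))+CX^{1/2}\Big(\int_M|\nabla u|^3\Big)^{1/2}.
\]
Young's inequality completes the proof.
\end{proof}

\subsection{Non-existence of stars}

\begin{prop}\label{prop:nostar}
There is a universal $\eps\in(0,1/2)$ such that $M$ contains no $\eps$-star with $N\ge\gamma(M)+\int_MR_-^{3/2}$ branches.
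\end{prop}

\begin{proof}
Consider such a star. We write $C$ for universal constants, and $o(1)$ for quantities bounded in absolute value by a function of $\eps$ which tends to $0$ with $\eps$. This function may depend on auxiliary functions of one real variable, but not on $M$, $g$, $N$ or the star. We write $o(N)=N\,o(1)$.

Put $J_j=|\nabla f_j|\nabla f_j$. The function $(f_j+h_j)/2$ is a competitor for $c(A_j)$, so (S1) and \eqref{eq:clarkson} give $\|h_j-f_j\|=o(1)$. Therefore
\begin{equation}\label{eq:J}
\int_M\big|\langle J_j,\nabla h_j\rangle-|\nabla h_j|^3\big|=o(1).
\end{equation}
Given a smooth function $\Phi$, apply Lemma~\ref{lem:pot}(b) to $\Phi(h_j)-\Phi(0)$, which vanishes outside $O_j$. By (S1), (S2) and \eqref{eq:J},
\begin{equation}\label{eq:Phi}
\int_M\Phi'(h_j)|\nabla h_j|^3=\Phi(1)-\Phi(0)+o(1).
\end{equation}

Assign to each index $j$ a label in $\{1,2,3\}$, independently and uniformly at random. According as the label is $1$, $2$ or $3$, let $(s_j,t_j)$ be $(1,1)$, $(-1,0)$ or $(0,-1)$. Define
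\[
u_0=\sum_js_jh_j,\qquad v_0=\sum_jt_jh_j.
\]
Let $u$ be given by Lemma~\ref{lem:hess} for $u_0$ and $A^\pm=\bigcup_{s_j=\pm1}A_j$. Define $v$ in the same way from $v_0$ and the $t_j$. Since the $O_j$ are disjoint, $|\nabla u_0|^3=\sum|s_j||\nabla h_j|^3$ almost everywhere. For every labelling we thus have
\begin{equation}\label{eq:bounds}
\int_M|\nabla u|^3\le CN,\qquad\int_{\{|u|\le1/2,\ \nabla u\ne0\}}\frac{|\nabla^2u|^2}{|\nabla u|}\le CN,
\end{equation}
and the same bounds hold for $v$.

\emph{Step 1: $\nabla u$ is close to $\nabla u_0$.} Let $P=\frac23\sum c(A_j)$. By (S1), the expectations of $\int|\nabla u_0|^3$ and $\int|\nabla u|^3$ are at most $P+o(N)$. The function $\psi=(u+u_0)/2$ satisfies $|\psi|\le1$, and $\psi=s_j$ on $A_j$ whenever $s_j\ne0$. With $J=\sum s_jJ_j$, Lemma~\ref{lem:pot}(b) and Young's inequality give
\begin{equation}\label{eq:dual}
\sum_js_j^2\,c(A_j)\le\frac23\int_M|J|^{3/2}+\frac13\int_M|\nabla\psi|^3+\int_M\Big|\sum_js_jf_j^2\Big|\,d\mu .
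\end{equation}
Conditionally on the values $|s_j|$, the signs of the non-zero $s_j$ are independent and symmetric. By Jensen's inequality we have, pointwise,
\[
\E|J|^{3/2}\le\E\Big(\sum_js_j^2|J_j|^2\Big)^{3/4}\le\E\sum_j|s_j||J_j|^{3/2}=\frac23\sum_j|\nabla f_j|^3,
\]
and likewise $\E|\sum s_jf_j^2|\le(\sum f_j^4)^{1/2}$. Taking expectations in \eqref{eq:dual} and using (S3), we obtain
\[
P\le\tfrac23P+\tfrac13\,\E\int_M|\nabla\psi|^3+16\eps N.
\]
Thus $\E\int|\nabla\psi|^3\ge P-48\eps N$, and \eqref{eq:clarkson} yields
\begin{equation}\label{eq:grad}
\E\int_M|\nabla(u-u_0)|^3=o(N).
\end{equation}

\emph{Step 2: $u$ is close to $u_0$.} Let $w=|u-u_0|\le2$. If $s_j\ne0$, then $wh_j$ is non-negative and vanishes on $A_j$. Lemma~\ref{lem:pot}(b) gives $\int\langle J_j,\nabla(wh_j)\rangle\le0$. Together with \eqref{eq:J}, this implies
\[
\int_Mw|\nabla h_j|^3\le\|J_j\|_{3/2}\Big(\int_{O_j}|\nabla w|^3\Big)^{1/3}+o(1).
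\]
Summing over these $j$ and using (S2), we get $\int w|\nabla u_0|^3\le CN^{2/3}\|\nabla w\|_3+o(N)$. By \eqref{eq:grad}, the expectation of the right-hand side is $o(N)$.

Both steps also apply to $v$. Hence the random variable
\[
\mathcal X=\int_M\Big(|\nabla(u-u_0)|^3+|\nabla(v-v_0)|^3+|u-u_0||\nabla u_0|^3+|v-v_0||\nabla v_0|^3\Big)
\]
has expectation $o(N)$. With probability at least $9/10$ we have $\mathcal X\le10\,\E\mathcal X$. The number $N_1\le N$ of indices with label $1$ has mean $N/3$, so $N_1\ge N/6$ with probability at least $1/5$. From now on we fix a labelling with $\mathcal X=o(N)$ and $N_1\ge N/6$.

\emph{Step 3: $|\nabla v|$ drops across the zero level of $u$.} Let $0<\tau<1/8$. Choose smooth functions $\zeta,\xi,\eta\colon\R\to[0,1]$ as follows:
\begin{itemize}
\item $\zeta$ is supported in $[-\tau,\tau]$ and $\zeta(0)=1$;
\item $\xi$ is supported in $[-2\tau,2\tau]$ and equals $1$ on $[-\tau,\tau]$;
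\item $\eta$ is independent of $\tau$, supported in $[-1/2,1/2]$ and equal to $1$ on $[-1/4,1/4]$.
\end{itemize}
Consider
\[
I=\int_M\zeta'(u)\,\eta(v)\,|\nabla u|^2|\nabla v|.
\]
By H\"older's inequality and $\mathcal X=o(N)$, we may replace $|\nabla u|^2|\nabla v|$ by
\[
|\nabla u_0|^2|\nabla v_0|=\sum_{j\text{ of label }1}|\nabla h_j|^3
\]
with an error $o(N)$. This density is dominated by both $|\nabla u_0|^3$ and $|\nabla v_0|^3$. We may therefore also replace $\zeta'(u)\eta(v)$ by $\zeta'(u_0)\eta(v_0)$, which equals $\zeta'(h_j)$ on each $O_j$ of label $1$. By \eqref{eq:Phi},
\begin{equation}\label{eq:lower}
I=-N_1+o(N).
\end{equation}
The same replacements, followed by \eqref{eq:Phi} with $\Phi'(t)=\xi(\pm t)$, give
\begin{equation}\label{eq:slab}
\int_{\{|u|\le\tau\}}|\nabla u|^3\le\int_M\xi(u)|\nabla u|^3\le2\tau N+o(N).
\end{equation}

\emph{Step 4: the drop is impossible.} The vector field $\zeta(u)\eta(v)|\nabla v|\nabla u$ is Lipschitz, tangent to $\Sigma$, and supported in the set $E=\{|u|\le\tau,\ |v|\le1/2\}$, near which $u$ and $v$ are smooth. Its divergence integrates to zero, so
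\[
|I|\le C\int_E\Big(|\nabla v|^2|\nabla u|+|\nabla^2v||\nabla u|+|\nabla v||\nabla^2u|\Big).
\]
Put $\delta=N^{-1}\int_E|\nabla u|^3\le C$. By H\"older's inequality and \eqref{eq:bounds},
\[
\int_E|\nabla v|^2|\nabla u|\le CN\delta^{1/3},\qquad\int_E|\nabla v||\nabla u|^2\le CN\delta^{2/3}.
\]
The Hessian of a smooth function vanishes almost everywhere on its critical set. The Cauchy--Schwarz inequality and \eqref{eq:bounds} therefore give
\begin{align*}
\int_E|\nabla^2v||\nabla u|&\le(CN)^{1/2}\Big(\int_E|\nabla v||\nabla u|^2\Big)^{1/2}\le CN\delta^{1/3},\\
\int_E|\nabla v||\nabla^2u|&\le(CN)^{1/2}\Big(\int_E|\nabla v|^2|\nabla u|\Big)^{1/2}\le CN\delta^{1/6}.
\end{align*}
Hence $|I|\le CN\delta^{1/6}$, with $C$ independent of $\tau$. In view of \eqref{eq:lower} and \eqref{eq:slab},
\[
\tfrac16\le C\big(2\tau+o(1)\big)^{1/6}+o(1).
\]
Fix $\tau$ with $C(2\tau)^{1/6}<1/12$. The last inequality then fails for all $\eps$ below a universal threshold.
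\end{proof}

\subsection{Proofs of the three-dimensional bounds}\label{sub:end}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Let $g_2$ be given by Lemma~\ref{lem:collar}, so that $n\ge\gamma(M)+\int(R_{g_2})_-^{3/2}dV_{g_2}$. Take $\eps$ from Proposition~\ref{prop:nostar}. Then $(M,g_2)$ contains no $\eps$-star with at least $n$ branches, and Proposition~\ref{prop:alt} provides an $(n,C_\eps)$-family for $g_2$. The integrals $\int|\nabla\vf_i|^3$ change by a universally bounded factor on passing from $g_2$ to $g_1$, and they are the same for $g_1$ and $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We argue as in \cite{Kor,CEG11}. Let $n=2k+2+\gamma(M)+\lceil Y_-^{3/2}\rceil$, and let $\nu$ be the area measure of $\partial\Omega$, normalized to have mass $1$. The case $\Omega=M$ is included.

By the trace theorem, $\nu$ lies in the dual of $W^{1,2}(M)$. Its images $\nu_t$ under the Neumann heat semigroup are probability measures with smooth positive densities. By the spectral theorem, they converge to $\nu$ in the dual norm as $t\to0$. Take $(n,C)$-families for the $\nu_t$. Along a subsequence, their members converge weakly in $W^{1,3}$ and almost everywhere, and their squares converge weakly in $W^{1,2}$. The limits $\vf_1,\dots,\vf_n\in W^{1,3}(M)$ thus satisfy \eqref{eq:family} for $\nu$.

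At least $n/2\ge k+1$ of the sets $\Omega\cap\{\vf_i>0\}$ have volume at most $2|\Omega|/n$. For these indices, H\"older's inequality gives
\[
\frac{\int_\Omega|\nabla\vf_i|^2}{\int_{\partial\Omega}\vf_i^2}\le\frac{C^{2/3}(2|\Omega|/n)^{1/3}}{|\partial\Omega|/(Cn)}=C'n^{2/3}\,\frac{|\Omega|^{1/3}}{|\partial\Omega|}.
\]
These functions are mutually orthogonal for both the numerator and the denominator. The min-max principle yields $\bar\sigma_k(\Omega,g)\le C'n^{2/3}$. The bound for $\bar\lambda_k$ follows in the same way, with $\Omega=M$ and $\nu$ the normalized volume.
\end{proof}

\section{\bf The Steklov spectrum of spin manifolds}\label{sec:spin}

Let $M$ be a spin manifold of dimension $m$. Its spinor bundle has rank $r=2^{\lfloor m/2\rfloor}$. Let $D$ be the Dirac operator, and let $A$ be the boundary operator, which is $D_\Sigma$ or $D_\Sigma\oplus(-D_\Sigma)$ according to the parity of $m$. Denote the spectral projections of $A$ by $\pi_{>0}$ and $\pi_{\ge0}$. We use two standard facts. The first is the spinorial Reilly formula (see \cite{HMR,Ba}):
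\begin{equation}\label{eq:reilly}
\int_M\Big(|\nabla\psi|^2+\frac R4|\psi|^2-|D\psi|^2\Big)=\int_\Sigma\Big(\langle A\psi,\psi\rangle-\frac H2|\psi|^2\Big).
\end{equation}
The second concerns the Atiyah--Patodi--Singer condition \cite{BB}. The restriction $D_0$ of $D$ to the $W^{1,2}$ spinors with $\pi_{\ge0}(\psi|_\Sigma)=0$ is closed and symmetric. Its adjoint $D_0^*$ is the restriction of $D$ to the $W^{1,2}$ spinors with $\pi_{>0}(\psi|_\Sigma)=0$. Elliptic regularity holds up to the boundary for both conditions.

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
By letting $\kappa\to0$ at the end, we may assume that $\kappa>0$. Put $\lambda=\kappa/2$ and $N=2rk$. The operator $D_0+i\lambda$ is injective with closed range, so $D_0^*-i\lambda$ is onto. By correcting arbitrary smooth extensions of the eigenspinors for $a_1,\dots,a_N$, we obtain an $N$-dimensional space $\mathcal V$ of smooth solutions of $D\psi=i\lambda\psi$, which $\psi\mapsto\pi_{>0}(\psi|_\Sigma)$ maps isomorphically onto the span of these eigenspinors.

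For $\psi\in\mathcal V$ we have $\int_\Sigma\langle A\psi,\psi\rangle\le a_N\int_\Sigma|\psi|^2$, and Green's formula for $D$ gives $2\lambda\int_M|\psi|^2\le\int_\Sigma|\psi|^2$. Hence \eqref{eq:reilly} implies
\[
\int_M|\nabla\psi|^2\le\Lambda\int_\Sigma|\psi|^2,\qquad\Lambda=a_N+\frac{h+\kappa}2 .
\]

Choose an $L^2(\Sigma)$-orthonormal basis $\psi_1,\dots,\psi_N$ of $\mathcal V$. For $x\in M$, let $\Psi(x)$ be the linear map $z\mapsto\sum z_i\psi_i(x)$ on $\mathbb C^N$, and set $F=(\Psi^*\Psi)^{1/2}$. This is a function with values in the Hermitian $N\times N$ matrices of rank at most $r$, and $\int_\Sigma F^2=\mathrm{Id}$. We use the Hilbert--Schmidt norm. The Araki--Yamagami inequality \cite{AY} states that
\[
|(X^*X)^{1/2}-(Y^*Y)^{1/2}|^2\le2|X-Y|^2 .
\]
Applying it in parallel frames along geodesics shows that $F$ is Lipschitz and $|\nabla F|^2\le2\sum|\nabla\psi_i|^2$ almost everywhere. Thus $\int_M|\nabla F|^2\le2\Lambda N$.

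Let $e_0,e_1,\dots$ be a real orthonormal basis of $L^2(\Sigma)$ of Steklov eigenfunctions, and let $F_j=\int_\Sigma e_jF$. Then $\sum|F_j|^2=N$. Since $F_jF(x)$ has rank at most $r$,
\[
|F_j|^4=\Big(\int_\Sigma e_j\tr(F_jF)\Big)^2\le r\int_\Sigma|F_jF|^2=r|F_j|^2 .
\]
Hence $\sum_{j\ge k}|F_j|^2\ge N-rk=N/2$. As harmonic extensions minimize energy,
\[
\tfrac N2\,\sigma_k\le\sum_j\sigma_j|F_j|^2\le\int_M|\nabla F|^2\le2\Lambda N.\qedhere
\]
\end{proof}

\section{\bf Large eigenvalues on coverings and balls}\label{sec:large}

The examples rely on two known constructions. The first is due to Lawson and Michelsohn \cite{LM}. Let $W$ be a compact domain with $H>0$ in a Riemannian $m$-manifold. Consider an embedded $p$-disc, $1\le p\le m-2$, which meets $W$ only along its own boundary, where it is orthogonal to $\partial W$. Then a $p$-handle with this core can be attached to $W$ so that $H>0$ is preserved, changing $W$ only in an arbitrarily small neighborhood of the disc.

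The second is the comparison of coverings with graphs, due to Brooks \cite{Br}. Let $X$ be a compact connected Lipschitz domain in a Riemannian manifold, such that $\pi_1(X)$ surjects onto the free group of rank two. Let $\Gamma\subset\partial X$ have positive area. The free group has a sequence of finite quotients, of orders $n\to\infty$, whose Cayley graphs are expanders \cite{Lu}. The corresponding $n$-sheeted coverings $X_n$ satisfy a Poincar\'e inequality with a constant independent of $n$. The trace inequality is local, so it also holds uniformly. If $\Gamma_n$ is the preimage of $\Gamma$, there is thus $c>0$ such that
\begin{equation}\label{eq:expander}
\int_{X_n}|\nabla f|^2\ge c\,\min_{a\in\R}\int_{\Gamma_n}(f-a)^2\qquad\text{for all $n$ and all }f\in W^{1,2}(X_n).
\end{equation}

\begin{prop}\label{prop:sharp}
For each of the three quantities $k$, $\gamma$ and $Y_-^{3/2}$, there is a sequence of three-manifolds and indices $k$, labelled by $n\to\infty$, along which this quantity is $O(n)$, the other two are bounded, and $\bar\sigma_k\ge c\,n^{2/3}$ with $c>0$.
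\end{prop}

\begin{proof}
In each case the volume and the boundary area will be comparable to $n$, so it is enough to bound $\sigma_k$ from below.

For $Y_-$, take $k=1$ and the coverings $X_n=P_n\times S^1$ of $X=P\times S^1$, where $P$ is a hyperbolic pair of pants with geodesic boundary. Apply \eqref{eq:expander} with $\Gamma=\partial X$. These manifolds are orientable and irreducible with incompressible boundary, so $\gamma=0$. Since $R=-2$ and $H=0$, we have $Y_-^{3/2}=O(n)$.

For $\gamma$, take $k=1$ and the coverings of a handlebody $X\subset\R^3$ of genus two with $H>0$. Here $Y_-=0$ and $\gamma(X_n)\le b_1(X_n)=n+1$.

For $k$, join $n$ unit balls in $\R^3$ into a straight chain by congruent $1$-handles, keeping $H>0$. Then $\gamma=Y_-=0$. The chain splits into $n$ Lipschitz pieces of at most three shapes. A function with zero mean on the part of $\Sigma$ in each piece has Rayleigh quotient at least a fixed $c>0$. These are $n$ linear conditions, so $\sigma_n\ge c$.
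\end{proof}

For $m\ge4$, the topology of the second family can be removed without losing the curvature conditions.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $W\subset\R^m$ be a ball with two $1$-handles and $H>0$. Choose a compact Lipschitz domain $X\subset W$ which meets $\partial W$ exactly in a small closed disc $\Gamma$, and whose inclusion induces an isomorphism of fundamental groups. Let $X_n\subset W_n$ be coverings satisfying \eqref{eq:expander}. Then $W_n$ is a ball with $n+1$ one-handles, isometrically immersed in $\R^m$.

Choose disjoint embedded circles in $\partial W_n\smallsetminus\Gamma_n$, one for each handle, each running once over its own handle and missing the others. Since $m\ge4$, Whitney's immersion theorem shows that the image of each circle bounds an immersed $2$-disc in $\R^m$ which leaves it in the direction of the outward normal. Glue abstract tubular neighborhoods of these discs to a slight enlargement of $W_n$. This gives a flat manifold in which $W_n$ and the discs are embedded, and the discs are disjoint.

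As $2\le m-2$, we may attach $2$-handles along the discs, keeping $H>0$ and making no change near $X_n$. They cancel the $1$-handles. The result is a flat manifold $(B_n,g_n)$ with $H>0$, diffeomorphic to $B^m$, such that
\[
X_n\subset B_n,\qquad\Gamma_n\subset\partial B_n,\qquad|B_n|\le n|W|+1.
\]

It remains to suppress the rest of the boundary conformally. For a smooth function $0<\rho\le1$ on $\partial B_n$, equal to $1$ on $\Gamma_n$, let
\[
\sigma(\rho)=\inf_f\frac{\int_{B_n}|\nabla f|^2}{\min_a\int_{\partial B_n}(f-a)^2\rho}.
\]
Let $\rho$ tend almost everywhere to the indicator function of $\Gamma_n$. By compactness of the trace, the denominators converge uniformly on bounded subsets of $W^{1,2}(B_n)$. In view of \eqref{eq:expander}, we can therefore fix $\rho$ with $\sigma(\rho)\ge c/2$.

Now choose a smooth function $\omega$ with $\min\rho\le\omega^{m-1}\le1$, such that $\omega^{m-1}=\rho$ on $\partial B_n$ and $\omega=1$ outside a collar. As the collar shrinks, $\omega\to1$ almost everywhere. The energies $\int\omega^{m-2}|\nabla f|^2$ are uniformly coercive, so weak lower semicontinuity and compactness of the trace give $\liminf\sigma_1(B_n,\omega^2g_n)\ge\sigma(\rho)$. For a thin collar we conclude that
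\[
\bar\sigma_1(B_n,\omega^2g_n)\ge\frac c4\,n|\Gamma|\,(n|W|+1)^{\frac{2-m}m}\ge c'n^{2/m},
\]
with $c'>0$ independent of $n$.
\end{proof}

\end{document}
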